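\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Random walks on solvable Lie groups]{Random Walks on Solvable Lie Groups: The local limit theorem in any rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the local limit theorem on all non-nilpotent exponential solvable Lie groups in Varopoulos' class of polynomial decay. The step distribution needs no density and no symmetry, and it may have finite support. We identify the exponent, which can be irrational, and the limit measure. On the other exponential groups we prove a stretched exponential upper bound. As a consequence we obtain the exact long time asymptotics of the heat kernel on every homogeneous Hadamard manifold.
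\end{abstract}

\maketitle

\section{Introduction, results and discussion}

\subsection{Motivation}

The local limit problem for a probability measure $\mu$ on a Lie group asks for constants $c_n$ such that $c_n\mu^{*n}$ converges vaguely to a nonzero Radon measure; see the survey \cite{Br}. For solvable groups of exponential growth, the model case is the group of maps $z\mapsto e^{a}z+b$ of the line. Le Page and Peign\'e \cite{LP1} proved for a class of absolutely continuous measures on this group that
\begin{equation}\label{eq:affine}
n^{3/2}\rho^{-n}\mu^{*n}\longrightarrow m\neq0
\end{equation}
for a suitable $\rho\in(0,1]$. We look for the analogue of \eqref{eq:affine} on solvable groups of arbitrary rank, and for measures that may be singular.

It helps to recall where \eqref{eq:affine} comes from. A product of $n$ independent maps has translation part $\sum_{j\le n}e^{S_{j-1}}b_j$, where $S_j=a_1+\dots+a_j$. This sum has size about $\exp(\max_jS_j)$. If $\mu$ has a density, the chance that it falls into a fixed interval is exponentially small in $\max_j S_j$. So only paths with a bounded maximum matter, and these are counted by Wiener--Hopf factorization. Neither step is available in general. In higher rank several maxima have to be bounded at once. If $\mu$ has finite support, the path $(S_j)$ may determine the whole product.

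To our knowledge, the state of the problem is as follows. For nilpotent groups it is solved without any density assumption, by B\'enard and Breuillard \cite{BB2}, following Diaconis and Hough \cite{DH,Ho}. For solvable groups of exponential growth, limits have been obtained for affine groups and their products with $\R^k$ \cite{LP1,LP2}, and in examples where spherical analysis applies \cite{Bo,AJ}. The general results are those of Varopoulos \cite{V1,V2}, and concern symmetric densities and heat kernels. He showed that the correction to $\rho^n$ is polynomial if a certain cone defined by the roots is nonempty, and is at most $e^{-cn^{1/3}}$ otherwise. He also found that the polynomial order is governed by Brownian motion in this cone. These results are estimates and do not give a limit.

Our approach comes from Duraj's work \cite{Du} on random walks with drift in cones. He removes the drift by a Cram\'er transform and proves a bound on the survival probability that is uniform, and polynomial, in the starting point. By time reversal he applies this bound at the far end of the path. An exponential weight then absorbs the polynomial factor, so that a sum and a limit can be interchanged. In our problem the sum runs over all translates of Varopoulos' cone. The exponential weight is not given in advance, and we extract it from the noncommutativity of the steps.

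Subsection \ref{sub:results} contains the assumptions and results. All proofs are in Section \ref{sec:proofs}.

\subsection{Assumptions and statement of results}\label{sub:results}

Let $G$ be a connected, simply connected, solvable Lie group that is not nilpotent. We write $|g|$ for the distance from $g$ to the identity in a left invariant Riemannian metric, and $\bar g$ for the image of $g$ in $G/[G,G]\cong\R^d$. By Lie's theorem, the maps $\operatorname{Ad}(g)$ are simultaneously triangular over $\CC$. Their diagonal entries are $e^{\lambda(\bar g)}$ for certain real-linear maps $\lambda:\R^d\to\CC$, called the \emph{roots}.

\medskip\noindent
\textbf{Assumption 1 (No imaginary roots):} Every nonzero root has a nonzero real part.
\medskip

This holds for all exponential groups, that is, those whose exponential map is a diffeomorphism. In particular it holds for all connected groups of real triangular matrices. Let $\mu$ be a probability measure on $G$.

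\medskip\noindent
\textbf{Assumption 2 (Cram\'er condition):} There are a linear form $\theta$ on $\R^d$ and $\varepsilon>0$ such that
\[
\int e^{\theta(\bar g)+\varepsilon|g|}\,\mu(dg)<\infty,\qquad \int\bar g\,e^{\theta(\bar g)}\,\mu(dg)=0 .
\]

For compactly supported $\mu$ this holds whenever $0$ is an interior point of the convex hull of the projected support. We put
\[
\rho=\int e^{\theta(\bar g)}\mu(dg),\qquad \hat\mu(dg)=\rho^{-1}e^{\theta(\bar g)}\mu(dg),
\]
and let $\hat\mu'$ be the image of $\hat\mu$ under $g\mapsto g^{-1}$.

\medskip\noindent
\textbf{Assumption 3 (Aperiodicity):} The support of $\mu$ generates a dense subgroup of $G$, and its projection is not contained in a coset of a proper closed subgroup of $\R^d$.
\medskip

We choose the Euclidean structure on $\R^d$ in which $\bar g$ has identity covariance under $\hat\mu$. Varopoulos' cone is
\[
K=\{v\in\R^d:\ \re\lambda(v)<0\text{ for every nonzero root }\lambda\}.
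\]

\medskip\noindent
\textbf{Assumption 4 (Polynomial class):} $K\ne\emptyset$.
\medskip

This is condition (NC) of \cite{V1,V2}. Proposition \ref{prop:empty} shows that it cannot be dropped. Under this assumption $G=N\rtimes H$, where $N$ and $H$ are simply connected nilpotent groups and $H$ is a Cartan subgroup (Lemma \ref{lem:structure}). The group $G$ acts on $N\cong G/H$. A measure $\nu$ on $N$ is called $\hat\mu$-stationary if $\int g_*\nu\,\hat\mu(dg)=\nu$.

Let $\fh=\fh^1\supset\fh^2\supset\cdots$ be the lower central series of the Lie algebra of $H$, and let $D=\sum_i i\dim(\fh^i/\fh^{i+1})$ be the degree of growth of $H$. Let $p\geq1$ be the degree of homogeneity of the positive harmonic function on $K$ that vanishes on $\partial K$. Thus $p=1$ if $d=1$. Otherwise $p(p+d-2)$ is the first Dirichlet eigenvalue of $K\cap\mathbb S^{d-1}$. Put
\[
\gamma=p+\frac D2 .
\]

\begin{thm}\label{thm:main}
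Under Assumptions 1--4 there are nonzero Radon measures $\nu$ and $\nu'$ on $N$, stationary for $\hat\mu$ and $\hat\mu'$ respectively, such that for every $f\in C_c(G)$
\[
\lim_{n\to\infty}\frac{n^{\gamma}}{\rho^{n}}\int f\,d\mu^{*n}
=\int_N\int_H\int_N f(uhv^{-1})\,e^{-\theta(\bar h)}\,\nu(du)\,dh\,\nu'(dv).
\]
Here $dh$ is a Haar measure on $H$. The right-hand side defines a nonzero Radon measure on $G$.
\end{thm}

For the affine group, stationary Radon measures in the centered case were constructed by Babillot, Bougerol and \'Elie \cite{BBE}. Theorem \ref{thm:main} requires no Diophantine condition on the support of $\mu$. As far as we know, for general finitely supported measures it is new even in the setting of \eqref{eq:affine}.

Outside the polynomial class, our argument extends Varopoulos' upper bound to singular and nonsymmetric measures.

\begin{prop}\label{prop:empty}
Suppose that Assumptions 1--3 hold and $K=\emptyset$. For every compact $Q\subset G$ there are $c,C>0$ such that $\mu^{*n}(Q)\le C\rho^ne^{-cn^{1/3}}$ for all $n$.
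\end{prop}

We do not obtain exact asymptotics when $K=\emptyset$, and we do not treat groups with purely imaginary roots.

Since $\mu$ need not have compact support, the theorem applies to Brownian motion.

\begin{cor}[Heat kernel]\label{cor:heat}
Let $G$ satisfy Assumptions 1 and 4. Let $\mathsf k_t$ be the heat kernel of the Laplace--Beltrami operator $\Delta$ of any left invariant metric, and let $\lambda_*$ be the bottom of the spectrum of $-\Delta$. Compute $p$ in the quotient metric on $\R^d$. Then there is a positive solution $\Psi$ of $\Delta\Psi+\lambda_*\Psi=0$ such that, locally uniformly in $x$ and $y$,
\[
\mathsf k_t(x,y)\sim\Psi(x^{-1}y)\,e^{-\lambda_*t}\,t^{-\gamma},\qquad t\to\infty .
\]
\end{cor}

By Azencott and Wilson \cite{AW}, a simply connected homogeneous manifold of nonpositive curvature is isometric to a group $\R^k\times(N\rtimes A)$ with a left invariant metric, where $A$ is abelian and some element of $A$ contracts the nilpotent group $N$. So Corollary \ref{cor:heat} covers all such manifolds except the flat ones, where the kernel is explicit. For symmetric spaces the asymptotics is known \cite{AJ}. The corollary also shows that the ratios $\mathsf k_t(x,y)/\mathsf k_t(z,z)$ converge on these manifolds. Davies \cite{Da} conjectured this for all Riemannian manifolds; the analogous statement for graphs is false \cite{Ko}.

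Some further work is related to the proof. Separating the two ends of the path from its middle is the method of \cite{LP1}. Exchanges of steps were used on nilpotent groups in \cite{DH}. We combine them with the elementary Littlewood--Offord bound for lacunary sums. Tang \cite{Ta} plays a polynomial bound against an exponential cost to get an upper bound of order $\rho^nn^{-3/2}$ on certain nonunimodular graphs. A nonlattice local limit theorem in Euclidean cones appears in \cite{PPS}. We do not use it, since we need a version on $H$.

\begin{example}[Triangular matrices]
Let $G$ be the group of real upper triangular $3\times3$ matrices with positive diagonal and determinant one. Its nonzero roots are $\log(g_{11}/g_{22})$, $\log(g_{22}/g_{33})$ and their sum. Here $H$ is the diagonal subgroup and $d=D=2$. If the first two roots have correlation $\varrho$ under $\hat\mu$, then $K$ has opening $\arccos(-\varrho)$, and
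\[
\gamma=1+\frac{\pi}{\arccos(-\varrho)} .
\]
Every value $\gamma>2$ occurs for a finitely supported measure. Indeed, take a finitely supported centered aperiodic law on $H\cong\R^2$ and adjust its correlation by a linear map. Then mix it with point masses at the elementary matrices $I+E_{12}$ and $I+E_{23}$. The choice $\varrho=-1/2$ gives the exponent $4$ of the symmetric space $SL_3(\R)/SO(3)$.

For an example with nonabelian $H$, let the Heisenberg group act on $N=\R$ through a nontrivial positive character. Then $p=1$, $D=4$ and $\gamma=3$.
\end{example}

\section{Proofs}\label{sec:proofs}

Let $g_1,g_2,\dots$ be independent with law $\hat\mu$, and put
\[
X_n=g_1\cdots g_n,\qquad S_n=\bar X_n,\qquad \mathcal F_n=\sigma(g_1,\dots,g_n).
\]
The walk $S$ is centered, and $|g_1|$ has an exponential moment. Since $g\mapsto\theta(\bar g)$ is a homomorphism,
\begin{equation}\label{eq:tilt}
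\int f\,d\mu^{*n}=\rho^n\,\E\big[f(X_n)e^{-\theta(S_n)}\big].
\end{equation}
It therefore suffices to study $\E f(X_n)$ for $f\in C_c(G)$.

For a given $n$, the \emph{reversed walk} has steps $g_i'=g_{n+1-i}^{-1}$, so that $X_i'=X_n^{-1}X_{n-i}$. Its step law $\hat\mu'$ satisfies the same assumptions as $\hat\mu$, with the same covariance. All statements below thus apply to it, and its objects carry a prime. The letters $c,C$ denote positive constants that may change from line to line.

We shall find the contribution of the paths that stay in a fixed translate of $K$, and then move the translate to infinity. The main work is to justify interchanging this limit with $n\to\infty$.

\subsection{The structure of the group}

\begin{lemma}\label{lem:structure}
There is a set $\Lambda$ of nonzero roots with the following properties.
\begin{enumerate}
\item[(i)] Every nonzero root is a sum of elements of $\Lambda$, with repetitions allowed.
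\item[(ii)] For each $\lambda\in\Lambda$ there is a continuous homomorphism $\Phi_\lambda$ from $G$ to the affine group of $\CC$, with nonabelian image, of the form $\Phi_\lambda(g)z=e^{\lambda(\bar g)}z+b_\lambda(g)$.
\end{enumerate}
If $K\neq\emptyset$, then $G=N\rtimes H$, where $H$ is a Cartan subgroup and $N\subset[G,G]$ is nilpotent.
\end{lemma}

\begin{proof}
Let $\fh$ be a Cartan subalgebra of the Lie algebra $\fg$ of $G$. Decompose $\fg_\CC=\fh_\CC\oplus\bigoplus_{\lambda\ne0}\fg_\lambda$ into generalized weight spaces. Each $\fg_\lambda$ lies in $[\fg,\fg]_\CC$. Hence $\fh$ projects onto $\R^d$, and the weights are identified with the roots. The spaces $\fg_\lambda$ generate the complexification of an ideal $\fn\subset[\fg,\fg]$. This ideal is nilpotent, and $\fg=\fh+\fn$.

Let $\Lambda$ be the set of weights of $\fh$ on $(\fn/[\fn,\fn])_\CC$. This space is spanned by the images of the $\fg_\lambda$. So $0\notin\Lambda$, and $\fh\cap\fn\subset[\fn,\fn]$. The successive quotients of the lower central series of $\fn$ are quotients of tensor powers of $\fn/[\fn,\fn]$. Thus every weight of $\fn_\CC$ is a sum of elements of $\Lambda$, which gives (i). If $K\ne\emptyset$, no such sum vanishes. Then $\fh\cap\fn=0$, and $G=N\rtimes H$ because $G$ is simply connected.

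Fix $\lambda\in\Lambda$. Apply Lie's theorem to the dual of the corresponding weight space of $(\fn/[\fn,\fn])_\CC$. This gives a nonzero linear map $\chi:\fn\to\CC$ that vanishes on $[\fn,\fn]$ and satisfies $\chi([Z,Y])=\lambda(Z)\chi(Y)$ for $Z\in\fh$, $Y\in\fn$. Extend $\chi$ by zero on $\fh$. Then
\[
\chi([Z,Y])=\lambda(Z)\chi(Y)-\lambda(Y)\chi(Z)\qquad\text{for all }Z,Y\in\fg .
\]
So $Z\mapsto\left(\begin{smallmatrix}\lambda(Z)&\chi(Z)\\0&0\end{smallmatrix}\right)$ is a Lie algebra homomorphism with nonabelian image. It integrates to $\Phi_\lambda$.
\end{proof}

From now on we assume $K\ne\emptyset$, except in Lemma \ref{lem:swap} and the proof of Proposition \ref{prop:empty}. Fix $x_0\in K$ and put
\[
\beta(v)=\max_{\lambda\in\Lambda}\frac{\re\lambda(v)}{|\re\lambda(x_0)|},\qquad
\mathcal M_n=\max_{0\le j\le n}\beta(S_j),\qquad
\tau_x=\inf\{j\geq0:x+S_j\notin K\}.
\]
The function $\beta$ is subadditive and Lipschitz, and $Mx_0+v\in K$ if and only if $\beta(v)<M$. By convexity of $K$,
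\begin{equation}\label{eq:mono}
\tau_x\le\tau_y\qquad\text{if }y-x\in K .
\end{equation}

Write $g_j=u_jh_j$ and $X_n=U_nY_n$, with $u_j,U_n\in N$ and $h_j,Y_n\in H$. Then
\begin{equation}\label{eq:product}
Y_n=h_1\cdots h_n,\qquad U_n=\prod_{j=0}^{n-1}Y_ju_{j+1}Y_j^{-1},
\end{equation}
with factors ordered from left to right. The inclusion $H\to G$ and the projections $G\to H\to\R^d$ are homomorphisms, hence Lipschitz. In particular, on $H$ the function $|\cdot|$ is comparable to an intrinsic Riemannian distance.

Let $|\cdot|_N$ be the distance to the identity in a left invariant Riemannian metric on $N$. For $g=uh$ and $y\in H$ with $\beta(\bar y)\le0$, we have
\begin{equation}\label{eq:contract}
|yuy^{-1}|_N\le C(1+|y|)^C\exp\big(c\beta(\bar y)+C|g|\big).
\end{equation}
To see this, write $g$ as a product of at most $|g|+1$ elements of the unit ball. Then \eqref{eq:product} gives $|u|_N\le Ce^{C|g|}$. On $\fg_\lambda$, the map $\operatorname{Ad}(y)$ is $e^{\lambda(\bar y)}$ times a polynomial in $\log y$. Finally, $\re\lambda(\bar y)\le c\beta(\bar y)$ for every nonzero root, by Lemma \ref{lem:structure}(i).

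\subsection{Uniform estimates for the driftless walk}

We first state the three limit theorems that we use.

\medskip\noindent
\textbf{(A)} (Denisov and Wachtel \cite[Theorems 1 and 3]{DW1}, extended to all convex cones in \cite{DW2}; classical for $d=1$.) There are a function $V\ge0$ on $K$, not identically zero, and a $K$-valued random vector $\Xi$ with a positive density on $K$, such that
\[
n^{p/2}\,\E\big[\psi(S_n/\sqrt n);\tau_x>n\big]\longrightarrow V(x)\,\E\psi(\Xi)
\]
for all $x\in K$ and all bounded continuous $\psi$.
\medskip

For the other two, identify $H$ with $\fh$ by the exponential map. Choose subspaces $\fm_i$ with $\fh^i=\fm_i\oplus\fh^{i+1}$, so that $\fm_1\cong\R^d$, and let $\delta_r$ act on $\fm_i$ as multiplication by $r^i$. As $r\to\infty$, the products $\delta_{1/r}(\delta_ra\cdot\delta_rb)$ converge locally uniformly to the graded group law $a\star b$. Both laws have inverse $a^{-1}=-a$, and Lebesgue measure is a Haar measure for both. The walk $Y$ is centered and aperiodic, and its steps have all moments.

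\medskip\noindent
\textbf{(B)} (Invariance principle; see \cite{BB1}.) The processes $(\delta_{1/\sqrt n}Y_{\lfloor nt\rfloor})_{t\geq 0}$ converge in law to a left invariant diffusion $W$ on $(\fh,\star)$. Its generator is $\mathcal L=\frac12\sum_{i=1}^dE_i^2+E_0$, where $E_1,\dots,E_d$ is an orthonormal basis of $\fm_1$ and $E_0\in\fm_2$. The variable $W_t$ has the law of $\delta_{\sqrt t}W_1$ and has a bounded continuous density $\varphi_t$.

\medskip\noindent
\textbf{(C)} (Local limit theorem with two-sided moderate deviations \cite{BB2}.) There is $\varepsilon_0>0$ such that, for every $f\in C_c(H)$,
\[
\sup_{|a|,|b|\le n^{1/2+\varepsilon_0}}\big|\E f(aY_nb)-\E f\big(a\,\delta_{\sqrt n}(W_1)\,b\big)\big|=o(n^{-D/2}).
\]

When $H$ is abelian, (B) and (C) are the theorems of Donsker and Stone \cite{St}.

By Guivarc'h \cite{Gu}, $1+|y|$ is comparable to $1+\max_i\|y^{(i)}\|^{1/i}$, where $y^{(i)}$ is the component of $y$ in $\fm_i$. Consequently the ball of radius $r\ge1$ in $H$ is covered by $Cr^D$ left translates of the unit ball. We also have
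\begin{equation}\label{eq:moments}
\E|Y_n|^q\le C_qn^{q/2}\qquad\text{for all }q\geq1 .
\end{equation}
Indeed, give weight $i$ to the coordinates on $\fm_i$. Since $h_1$ is centered, the Campbell--Hausdorff formula shows that $P\mapsto\E P(\,\cdot\,h_1)-P$ lowers the weighted degree of a polynomial by at least two. So $\E P(Y_n)=O(n^{k/2})$ if $P$ has weighted degree $k$. Applying this to even powers of the coordinates gives \eqref{eq:moments}.

Call a time $j\ge1$ \emph{bad} if
\[
\beta(S_j)>-j^{1/4}\qquad\text{or}\qquad\max_{i\le j+1}|g_i|>j^{1/8}.
\]
Let $\mathcal B_{n,m}$ be the event that some time in $[m,n/2]$ is bad for the walk or for the reversed walk. Let
\[
\Omega_n(r)=\{|Y_n|\le r,\ \mathcal M_n\le r\}.
\]
The goal of this subsection is the following pair of bounds.

\begin{prop}\label{prop:apriori}
There are $C$ and $C_0\geq 1$ such that for all $n,m,r\ge1$
\[
\PP(\Omega_n(r))\le Cr^{C_0}n^{-\gamma},\qquad
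\PP(\Omega_n(r)\cap\mathcal B_{n,m})\le Cr^{C_0}m^{-1/8}n^{-\gamma}.
\]
\end{prop}

We need three lemmas. The first is Duraj's bound. It is proved in \cite{Du} under a smoothness assumption that our cone need not satisfy, so we give a proof based on convexity.

\begin{lemma}\label{lem:duraj}
For all $x\in K$ and $n\ge1$ we have $\PP(\tau_x>n)\le C(1+|x|)^pn^{-p/2}$.
\end{lemma}

\begin{proof}
Fix $x_1$ with $V(x_1)>0$. By (A) there is $k_0$ such that, for $k\ge k_0$,
\[
\PP\big(\tau_{x_1}>k,\ \operatorname{dist}(x_1+S_k,\partial K)>\sqrt k\big)\ge ck^{-p/2}.
\]
Take $k=k_0+\lceil|x|^2\rceil$. On this event $x_1+S_k-x\in K$. By \eqref{eq:mono}, the Markov property and (A),
\[
ck^{-p/2}\,\PP(\tau_x>n)\le\PP(\tau_{x_1}>k+n)\le Cn^{-p/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:bad}
For all $x\in K$ and $m,n\ge1$,
\[
\PP\big(\tau_x>n,\ \text{some time in }[m,0.9n]\text{ is bad}\big)\le C(1+|x|)^{2p+1}m^{-1/8}n^{-p/2}.
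\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:duraj} we may assume $m\ge60$. Let $m\le k\le0.9n$ and $l=\lfloor1.1k\rfloor$. Let $B_k\in\mathcal F_l$ be the event that some time in $[k,1.05k]$ is bad.

The probability that one of the first $l$ steps has norm greater than $k^{1/8}$ is at most $Cke^{-ck^{1/8}}$. If this does not happen, then on $B_k$ there is a first $j\in[k,1.05k]$ with $\beta(S_j)>-j^{1/4}$. On $\{\tau_x>j\}$ the point $x+S_j$ is then within distance $C(k^{1/4}+|x|)$ of one of the hyperplanes $\{\re\lambda=0\}$, $\lambda\in\Lambda$. To survive until time $l$, the walk must stay on one side of this hyperplane for at least $k/30$ further steps. By the one-dimensional case of Lemma \ref{lem:duraj}, this has conditional probability at most $C(k^{1/4}+|x|)k^{-1/2}$. Bounding $\PP(\tau_x>k)$ by Lemma \ref{lem:duraj} as well, we get
\[
\PP(B_k,\tau_x>l)\le C(1+|x|)^{p+1}k^{-p/2-1/4}.
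\]
Since $n-l\ge n/100$, the Markov property, Lemma \ref{lem:duraj} and H\"older's inequality give, for any $q>1$,
\begin{align*}
\PP(B_k,\tau_x>n)&\le Cn^{-p/2}\,\E\big[(1+|x|+|S_l|)^p;B_k,\tau_x>l\big]\\
&\le C_qn^{-p/2}(1+|x|)^pk^{p/2}\,\PP(B_k,\tau_x>l)^{1-1/q}.
\end{align*}
For $q=4p+2$ this is at most $C(1+|x|)^{2p+1}k^{-1/8}n^{-p/2}$. Now sum over the values $k_0=m$, $k_{i+1}=\lfloor1.05k_i\rfloor+1$ that do not exceed $0.9n$.
\end{proof}

\begin{lemma}\label{lem:split}
Let the event $B$ depend on the first $k$ of $n$ steps and the event $B'$ on the last $l$, where $n-k-l\ge n/6$. Then for $r\ge1$
\[
\PP(B,B',|Y_n|\le r)\le Cr^Dn^{-D/2}\,\PP(B)\,\PP(B')+Cn^{-\gamma-1}.
\]
\end{lemma}

\begin{proof}
Since $B$ and $B'$ are independent, we may assume that $n$ is large and $r\le\sqrt n$. Write $Y_n=Y_k\tilde Y(Y_l')^{-1}$, where $\tilde Y$ is the product of the middle steps. By \eqref{eq:moments},
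\begin{equation}\label{eq:moderate}
\PP\big(\max(|Y_k|,|Y_l'|)>n^{1/2+\varepsilon_0/2}\big)\le Cn^{-\gamma-1}.
\end{equation}
Outside this event, condition on the first $k$ and last $l$ steps. Cover the ball of radius $r$ by $Cr^D$ left translates of the unit ball. By (C) and the boundedness of $\varphi_1$, each translate contains $Y_n$ with conditional probability at most $Cn^{-D/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
We may assume that $n$ is large and $m\le n$. Put $x=Crx_0$ with $C$ large. Since $S_i'=S_{n-i}-S_n$, on $\Omega_n(r)$ we have both $\tau_x>n$ and $\tau_x'>n$. Apply Lemma \ref{lem:split} with $k=\lfloor2n/3\rfloor$, $l=\lfloor n/6\rfloor$ and $B'=\{\tau_x'>l\}$.

The choice $B=\{\tau_x>k\}$ and Lemma \ref{lem:duraj} give the first bound. For the second, add to $B$ the condition that some time in $[m,n/2]$ is bad, and use Lemma \ref{lem:bad} with $k$ in place of $n$. Bad times of the reversed walk are treated by exchanging the two ends.
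\end{proof}

\subsection{The cost of leaving the cone}

The next lemma replaces the assumption of a density. It does not use Assumption 4.

\begin{lemma}\label{lem:swap}
Let $\lambda\in\Lambda$, $\alpha=\re\lambda$ and $R>0$. There are $c,C>0$ such that, for all integers $t\geq0$, all $M\ge0$ and all $z\in\CC$,
\[
\PP\Big(|\Phi_\lambda(X_t)z|\le R,\ \max_{j\le t}\alpha(S_j)\ge M\Big)\le Ce^{-cM}.
\]
\end{lemma}

\begin{proof}
Put $\Gamma(g,\tilde g)=b_\lambda(\tilde gg)-b_\lambda(g\tilde g)$. The maps $\Phi_\lambda(g\tilde g)$ and $\Phi_\lambda(\tilde gg)$ have the same linear part. Hence, for $j+2\le t$, exchanging the steps $g_{j+1}$ and $g_{j+2}$ adds
\begin{equation}\label{eq:shift}
e^{\lambda(S_j)}\,\Gamma(g_{j+1},g_{j+2})
\end{equation}
to $\Phi_\lambda(X_t)z$. If $\Gamma(g_1,g_2)$ vanished almost surely, the elements of $\Phi_\lambda(\operatorname{supp}\mu)$ would commute. Then $\Phi_\lambda(G)$ would be abelian by Assumption 3, contrary to Lemma \ref{lem:structure}. So there is $\eta\in(0,1)$ with
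\[
\PP\big(\eta\le|\Gamma(g_1,g_2)|\le\eta^{-1}\big)\ge\eta .
\]

Let $L=\log(3\eta^{-2})$, $\sigma_0=0$ and
\[
\sigma_{k+1}=\min\{j\ge\sigma_k+2:\ \alpha(S_j)\ge\alpha(S_{\sigma_k})+L\}.
\]
The walk $\alpha(S_j)$ is centered, and it is nondegenerate by Assumptions 1 and 3. So these stopping times are almost surely finite. The variables
\[
Z_k=\max_{\sigma_k\le j\le\sigma_{k+1}}\alpha(S_j-S_{\sigma_k})
\]
are independent and identically distributed.

They also have an exponential moment. Indeed, $Z_0$ is at most $|\alpha(S_1)|+|\alpha(S_2)|+L$ plus an overshoot of the walk restarted at time $2$. Overshoots have exponential tails uniformly in the level. This follows from the fact that renewal measures are uniformly bounded on unit intervals \cite[Chapters XI, XII]{Fe}: a ladder height $\mathcal H$ satisfies $\PP(\mathcal H>s)\le C\sum_{i\ge0}\PP(\alpha(S_1)>s+i)$, and an overshoot exceeds $s$ with probability at most $C\sum_{i\ge0}\PP(\mathcal H>s+i)$.

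Let $\ell=\lfloor\epsilon M\rfloor$ for a small fixed $\epsilon>0$. The exponential Chebyshev inequality gives
\[
\PP\Big(\sigma_\ell>t,\ \max_{j\le t}\alpha(S_j)\ge M\Big)\le\PP(Z_0+\dots+Z_{\ell-1}\ge M)\le e^{-cM}.
\]
It remains to bound the probability of $B=\{\sigma_\ell\le t,\ |\Phi_\lambda(X_t)z|\le R\}$ for large $M$.

For $k<\ell$, let $T_k$ be the map on step sequences that exchanges $g_{\sigma_k+1}$ and $g_{\sigma_k+2}$. It preserves $\PP$ by the strong Markov property. It changes $S_j$ only for $j=\sigma_k+1$, so it preserves all $\sigma_i$ and $S_{\sigma_i}$. Thus the $T_k$ are commuting involutions. They also preserve the set
\[
J=\{k:\ \ell/2\le k<\ell,\ \ \eta\le|\Gamma(g_{\sigma_k+1},g_{\sigma_k+2})|\le\eta^{-1}\}.
\]

On $\{\sigma_\ell\le t\}$, the effects of the $T_k$ on $\Phi_\lambda(X_t)z$ add up, and they are given by \eqref{eq:shift} with $j=\sigma_k$. For $k\in J$ their moduli are at least $\eta3^{\ell/2}$. By the choice of $L$, each of these moduli is at least three times the previous one. So the sums over two different subsets of $J$ differ by at least $\frac12\eta3^{\ell/2}$, which exceeds $2R$ for large $M$.

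Therefore, whichever exchanges are made outside $J$, at most one of the $2^{|J|}$ choices inside $J$ produces a sequence in $B$. Averaging over the $2^\ell$ products of the $T_k$, we obtain
\[
\PP(B)\le\E\,2^{-|J|}\le(1-\eta/2)^{\lfloor\ell/2\rfloor},
\]
because the pairs $(g_{\sigma_k+1},g_{\sigma_k+2})$ are independent with law $\hat\mu\otimes\hat\mu$.
\end{proof}

We now combine this exponential cost with the polynomial bounds of Proposition \ref{prop:apriori}.

\begin{prop}\label{prop:tail}
For every compact $Q\subset G$ there are $C$ and $M_0$ such that
\[
\PP(X_n\in Q,\ \mathcal M_n\ge M)\le CM^{-1}n^{-\gamma}\qquad\text{for all }n\ge1,\ M\ge M_0 .
\]
\end{prop}

\begin{proof}
By summation over $M,2M,4M,\dots$, it suffices to prove the bound for
\[
B=\{X_n\in Q,\ M\le\mathcal M_n<2M\}.
\]
Choose $r\geq 1$ and $R$ so that $X_n\in Q\cup Q^{-1}$ implies $|Y_n|\le r$ and $|b_\lambda(X_n)|\le R$ for all $\lambda\in\Lambda$. Note that $\beta(v)\ge M$ implies $\re\lambda(v)\ge cM$ for some $\lambda\in\Lambda$. Put $t=\lceil M^{8(C_0+1)}\rceil$.

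If $t>n/2$, Lemma \ref{lem:swap} at time $n$ with $z=0$ gives $\PP(B)\le Ce^{-cM}\le CM^{-1}n^{-\gamma}$.

Let $t\le n/2$. For large $M$ we have $B\subset\Omega_n(2M)$, so Proposition \ref{prop:apriori} gives
\[
\PP(B\cap\mathcal B_{n,t})\le CM^{C_0}t^{-1/8}n^{-\gamma}\le CM^{-1}n^{-\gamma}.
\]
On $B\setminus\mathcal B_{n,t}$ the first $t$ and the last $t$ steps have norm at most $t^{1/8}$. Moreover $\beta(S_j)\le Cr<M$ for $t\le j\le n-t$. So $\beta(S_j)\geq M$ for some $j<t$ or some $j>n-t$.

Consider the first case. The walk with steps $g_{t+1},\dots,g_n$ then realizes its own event $\Omega_{n-t}(Ct^2)$, which has probability at most $Ct^{2C_0}n^{-\gamma}$. Condition on these steps and put $z=b_\lambda(g_{t+1}\cdots g_n)$. Since $b_\lambda(X_n)=\Phi_\lambda(X_t)z$, Lemma \ref{lem:swap} applies to the first $t$ steps. Summing over $\lambda\in\Lambda$, we find that this case has probability at most
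\[
Ce^{-cM}t^{2C_0}n^{-\gamma}\le CM^{-1}n^{-\gamma}.
\]
In the second case $X_n'\in Q^{-1}$, $\mathcal M_n'\le3M$, and $\beta(S_i')\ge M/2$ for some $i<t$. The same argument then applies to the reversed walk.
\end{proof}

\subsection{Weak convergence inside a fixed cone}

Let $x\in K$ and $B\in\mathcal F_m$. By the Markov property, (A), Lemma \ref{lem:duraj} and dominated convergence,
\begin{equation}\label{eq:doob}
\PP_x^V(B):=\lim_{n\to\infty}n^{p/2}\,\PP(B,\tau_x>n)=\E[V(x+S_m);B,\tau_x>m].
\end{equation}
These formulas are consistent in $m$. They define a measure $\PP_x^V$ of mass $V(x)$ on step sequences, which is the unnormalized Doob transform. We write $\E_x^V$ for its integral.

By Lemma \ref{lem:bad}, the $\PP_x^V$-measure of the sequences with a bad time in $[m,\infty)$ is $O(m^{-1/8})$. By \eqref{eq:contract},
\begin{equation}\label{eq:factor}
|Y_ju_{j+1}Y_j^{-1}|_N\le Cj^{-2}\qquad\text{if $j$ is not bad.}
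\end{equation}
So \eqref{eq:product} shows that $U_m$ converges $\PP_x^V$-almost everywhere to a limit $U_\infty\in N$. Let $\nu_{x,m}$ and $\nu_x$ be the images of $\PP_x^V$ under $U_m$ and $U_\infty$. Then $\nu_{x,m}\to\nu_x$ weakly. Put
\[
A_n^x(s)=\{\tau_x>sn,\ \tau_x'>sn\}.
\]

\begin{prop}\label{prop:fixed}
There is $\kappa\in(0,\infty)$ such that, for all $x\in K$ and $f\in C_c(G)$,
\[
n^\gamma\,\E\big[f(X_n);A_n^x(\tfrac12)\big]\longrightarrow\kappa\iiint f(uhv^{-1})\,\nu_x(du)\,dh\,\nu_x'(dv).
\]
\end{prop}

We first lift (A) from $\R^d$ to $H$. Let $\mathcal K=\{a\in\fh:\bar a\in K\}$.

\begin{lemma}\label{lem:meander}
There are measures $\omega_s$, $s>0$, carried by $\mathcal K$ and of mass $s^{-p/2}$, with the following property. If $x\in K$, $k_n\sim sn$, $F$ is bounded and $\mathcal F_m$-measurable, and $\psi$ is bounded and continuous on $\fh$, then
\[
n^{p/2}\,\E\big[F\,\psi(\delta_{1/\sqrt n}Y_{k_n});\tau_x>k_n\big]\longrightarrow\E_x^V[F]\;\omega_s(\psi).
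\]
Moreover $\omega_s(da)=w(s,a)\,da$, where $w$ is continuous and strictly positive on $(0,\infty)\times\mathcal K$.
\end{lemma}

\begin{proof}
It suffices to prove the convergence for $F=1$. The general case then follows by conditioning on $\mathcal F_m$, with domination provided by Lemma \ref{lem:duraj}.

Let $q=p+2$ and $l_i=\lfloor l/2^i\rfloor$. By Minkowski's inequality, independence, \eqref{eq:moments} and Lemma \ref{lem:duraj},
\begin{align*}
\E\big[|Y_l|^q;\tau_x>l\big]^{1/q}
&\le\sum_{i:\,l_i\geq1}\E\big[|Y_{l_{i+1}}^{-1}Y_{l_i}|^q;\tau_x>l_{i+1}\big]^{1/q}\\
&\le C_x\sum_il_i^{1/q}\le C_xl^{1/q}.
\end{align*}
Hence, for every $\eta>0$,
\begin{equation}\label{eq:tight}
n^{p/2}\,\PP\big(|Y_l|>\eta\sqrt n,\ \tau_x>l\big)\le C_x\,\eta^{-q}\,l/n .
\end{equation}
With $l=k_n$ this gives tightness, so we may assume that $\psi$ has compact support.

Let $0<\epsilon<s$ and $l=\lfloor\epsilon n\rfloor$. Apply (A) to the first $l$ steps and (B) to the later ones. We get
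\begin{equation}\label{eq:increment}
n^{p/2}\,\E\big[\psi\big(\delta_{1/\sqrt n}(Y_l^{-1}Y_{k_n})\big);\tau_x>k_n\big]\longrightarrow V(x)I_\epsilon ,
\end{equation}
where, with $\Xi$ independent of $W$,
\[
I_\epsilon=\epsilon^{-p/2}\,\E\big[\psi(W_{s-\epsilon});\ \sqrt\epsilon\,\Xi+\bar W_t\in K\text{ for all }t\le s-\epsilon\big].
\]
Here the survival event is a continuity set, because a Brownian motion that hits $\partial K$ leaves the closure of $K$ immediately.

On $\{|Y_l|\le\eta\sqrt n\}$, deleting the factor $Y_l^{-1}$ in \eqref{eq:increment} changes the value of $\psi$ by an amount that is uniformly small for small $\eta$ and large $n$. This is because $\psi$ has compact support and the rescaled group laws converge locally uniformly. By \eqref{eq:tight}, the complementary event contributes $O(\epsilon\eta^{-q})$. Therefore
\[
\lim_{\epsilon\to0}\limsup_{n\to\infty}\Big|n^{p/2}\,\E\big[\psi(\delta_{1/\sqrt n}Y_{k_n});\tau_x>k_n\big]-V(x)I_\epsilon\Big|=0 .
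\]
Taking one $x$ with $V(x)>0$ shows that $I_\epsilon$ has a limit $\omega_s(\psi)$ as $\epsilon\to0$. The asserted convergence then follows for every $x$. By (A), $\omega_s$ has mass $s^{-p/2}$ and is carried by $\mathcal K$.

The Markov property and (B) now give
\[
\omega_{s+t}(\psi)=\int\omega_s(da)\,\E\big[\psi(a\star W_t);\ a\star W_r\in\mathcal K\text{ for all }r\le t\big].
\]
By Dynkin's formula, $\frac{d}{ds}\omega_s(\psi)=\omega_s(\mathcal L\psi)$ for $\psi\in C_c^\infty(\mathcal K)$. The fields $E_1,\dots,E_d$ generate the Lie algebra of $(\fh,\star)$. So H\"ormander's theorem \cite{Hor} shows that $\omega_s$ has a density $w(s,\cdot)$, where $w$ is a smooth solution of $\partial_sw=\mathcal L^*w$ on $(0,\infty)\times\mathcal K$.

By Bony's maximum principle \cite{Bony}, a zero of the nonnegative solution $w$ propagates along the integral curves of $\pm E_1,\dots,\pm E_d$. By Chow's theorem, concatenations of such curves join any two points within the connected open set $\mathcal K$. A zero at time $s$ would thus force $\omega_s=0$. Hence $w>0$.
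\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fixed}]
Choose $r\geq1$ so that the $H$-component of every point of $\operatorname{supp}f$ has norm at most $r$. For $n>2m$ put
\[
X_{n,m}=U_mY_n(U_m')^{-1}.
\]
Both $f(X_n)$ and $f(X_{n,m})$ vanish unless $|Y_n|\le r$. In this proof, constants may depend on $x$ and $f$.

\emph{Step 1: a free middle piece.} Fix $m$ and $s\in(\frac14,\frac12)$. Put $k=\lfloor sn\rfloor$, $a=\delta_{1/\sqrt n}Y_k$ and $b=\delta_{1/\sqrt n}Y_k'$. Let $f_0\in C_c(H)$. By (C), the conditional expectation of $n^{D/2}f_0(Y_n)$, given the first $k$ and last $k$ steps, equals
\[
\varphi_{1-2s}(a^{-1}\star b)\int f_0\,dh+o(1),
\]
locally uniformly in $(a,b)$. It is uniformly bounded outside the event in \eqref{eq:moderate}, and that event is negligible. Apply Lemma \ref{lem:meander} to the two independent ends. For bounded continuous $F,F'$ on $N$ we get
\[
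n^\gamma\,\E\big[F(U_m)f_0(Y_n)F'(U_m');A_n^x(s)\big]\longrightarrow\kappa(s)\,\nu_{x,m}(F)\,\nu'_{x,m}(F')\int f_0\,dh,
\]
where
\[
\kappa(s)=\iint\varphi_{1-2s}(a^{-1}\star b)\,\omega_s(da)\,\omega_s'(db)<\infty .
\]
Products of bounded continuous functions determine weak convergence of finite measures. After inserting a cutoff in the variable $h$, we conclude that
\begin{equation}\label{eq:step1}
n^\gamma\,\E\big[f(X_{n,m});A_n^x(s)\big]\longrightarrow\kappa(s)\iiint f(uhv^{-1})\,\nu_{x,m}(du)\,dh\,\nu'_{x,m}(dv).
\end{equation}

\emph{Step 2: closing the gap.} The events $A_n^x(s)$ decrease in $s$. By \eqref{eq:mono} there is a point at which both $V$ and $V'$ are positive, so $\kappa(s)$ is nonincreasing. Let $\kappa$ be its limit as $s\uparrow\frac12$. Extending $w'$ by zero, we have
\[
\kappa(s)=\int_{\mathcal K} w(s,a)\,\E\,w'(s,a\star W_{1-2s})\,da .
\]
Fatou's lemma gives $\kappa\ge\int_{\mathcal K}w(\frac12,a)\,w'(\frac12,a)\,da>0$.

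On $A_n^x(s)\setminus A_n^x(\frac12)$, one of $\tau_x,\tau_x'$ lies in $(sn,n/2]$ and the other exceeds $n/4$. By Lemma \ref{lem:split} and (A),
\[
\limsup_{n\to\infty}n^\gamma\,\PP\big(A_n^x(s)\setminus A_n^x(\tfrac12),\ |Y_n|\le r\big)\le C\big(s^{-p/2}-2^{p/2}\big).
\]
Letting $s\uparrow\frac12$, we see that \eqref{eq:step1} also holds for $s=\frac12$, with the constant $\kappa$.

\emph{Step 3: replacing $X_{n,m}$ by $X_n$.} From \eqref{eq:product} and $X_n=X_{n-m}(X_m')^{-1}$ we get
\[
X_n=(U_m\zeta U_m^{-1})\,X_{n,m},\qquad\zeta=\prod_{j=m}^{n-m-1}Y_ju_{j+1}Y_j^{-1}.
\]
Fix a large $m_0$ and let $m\ge m_0$. The event $A_n^x(\frac12)\cap\{|Y_n|\le r\}$ is contained in $\Omega_n(C)$. By Proposition \ref{prop:apriori}, its intersection with $\mathcal B_{n,m_0}$ has probability at most $Cm_0^{-1/8}n^{-\gamma}$.

On the rest of this event, \eqref{eq:factor} bounds the factors of $\zeta$ with $j\le n/2$. For $j=n-i>n/2$ we have $Y_j=Y_nY_i'$, $|g_{j+1}|=|g_i'|\le i^{1/8}$ and $\beta(S_j)\le Cr-i^{1/4}$. So \eqref{eq:contract} bounds the corresponding factor by $Ci^{-2}$. Thus $|\zeta|_N\le C/m$.

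The first $m_0$ steps have norm at most $m_0^{1/8}$. Together with \eqref{eq:factor}, this confines $U_m$ to a compact set that depends on $m_0$ but not on $m$ or $n$. Hence $U_m\zeta U_m^{-1}$ tends to the identity as $m\to\infty$, uniformly in $n$ and in the path. Since $f$ is uniformly continuous,
\[
\limsup_{m\to\infty}\limsup_{n\to\infty}n^\gamma\,\E\big[|f(X_n)-f(X_{n,m})|;A_n^x(\tfrac12)\big]\le Cm_0^{-1/8}.
\]
As $m_0$ is arbitrarily large, the left-hand side is zero. Finally, $(u,v)\mapsto\int f(uhv^{-1})\,dh$ is bounded and continuous. We may therefore let $m\to\infty$ on the right of \eqref{eq:step1}, which proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By \eqref{eq:mono} and \eqref{eq:doob}, $\nu_x\le\nu_y$ whenever $y-x\in K$. So, as $M\to\infty$, the measures $\nu_{Mx_0}$ and $\nu'_{Mx_0}$ increase to measures $\nu$ and $\nu'$. These are nonzero, since $V(Mx_0)$ and $V'(Mx_0)$ are positive for large $M$.

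Let $f\in C_c(G)$ be nonnegative. Let $I(M)$ be the limit in Proposition \ref{prop:fixed} for $x=Mx_0$. If $f(X_n)\ne0$ and $A_n^{Mx_0}(\frac12)$ fails, then $\mathcal M_n\ge M-C$, where $C$ depends on $f$. By Proposition \ref{prop:tail}, for large $M$,
\[
I(M)\le\liminf_{n\to\infty}n^\gamma\,\E f(X_n)\le\limsup_{n\to\infty}n^\gamma\,\E f(X_n)\le I(M)+\frac CM<\infty .
\]
Letting $M\to\infty$ and using monotone convergence, we obtain
\[
\lim_{n\to\infty}n^\gamma\,\E f(X_n)=\kappa\iiint f(uhv^{-1})\,\nu(du)\,dh\,\nu'(dv)<\infty .
\]
The integral is finite for every such $f$, and both $\nu$ and $\nu'$ are nonzero. Hence both are finite on compact sets. We absorb $\kappa$ into $dh$ and apply \eqref{eq:tilt} to get the stated formula.

It remains to check stationarity. Decomposing \eqref{eq:doob} according to the first step gives
\[
\nu_x=\int\mathbf 1_{\{x+\bar g\in K\}}\;g_*\nu_{x+\bar g}\;\hat\mu(dg).
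\]
Take $x=Mx_0$. For fixed $g$ and large $M$, the measure $\nu_{Mx_0+\bar g}$ lies between $\nu_{Mx_0/2}$ and $\nu_{2Mx_0}$, so it increases to $\nu$. Monotone convergence gives $\nu=\int g_*\nu\,\hat\mu(dg)$. The same argument applies to $\nu'$. \qed

\subsection{The empty cone and the heat kernel}

\begin{proof}[Proof of Proposition \ref{prop:empty}]
By Lemma \ref{lem:structure}(i), the forms $\re\lambda$, $\lambda\in\Lambda$, are never all negative at the same point. By Gordan's theorem, some nontrivial nonnegative combination of them vanishes. Let $\alpha$ be a form that has a positive coefficient in this combination. Then $\max_{\lambda\in\Lambda}\re\lambda(v)<M$ implies $|\alpha(v)|\le CM$. Lemma \ref{lem:swap} with $z=0$ gives, for large $M$,
\[
\PP(X_n\in Q)\le Ce^{-cM}+\PP\Big(\max_{j\le n}|\alpha(S_j)|\le CM\Big)\le Ce^{-cM}+Ce^{-cn/M^2}.
\]
The last bound follows from the central limit theorem, applied to the increments over blocks of length $\lceil M^2\rceil$. Take $M=n^{1/3}$ and use \eqref{eq:tilt}.
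\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:heat}]
The measures $\mu_t=\mathsf k_t(e,\cdot)\,\mathrm{vol}$ form a convolution semigroup of probability measures. They have full support and Gaussian tails. Their projections to $\R^d$ are the laws of a Brownian motion with drift, whose covariance is scalar in the quotient metric. So every $\mu_t$ satisfies Assumptions 2 and 3, with the same $\theta$ and $p$, and with $\rho=e^{-at}$ for a constant $a$.

Put $\Psi_t(y)=t^\gamma e^{at}\,\mathsf k_t(e,y)$. Apply Theorem \ref{thm:main} to $\mu_{1/k}$ for an integer $k\geq1$. It shows that $\Psi_t\,\mathrm{vol}$ converges vaguely to a nonzero Radon measure as $t\to\infty$ along $\frac1k\mathbb N$. The limit does not depend on $k$, since all these sequences contain the integers.

By the local parabolic Harnack inequality, the functions $\Psi_t$ are bounded on each compact set, uniformly in $t\ge1$. By interior regularity, the functions $(s,y)\mapsto\Psi_{t+s}(y)$, $t\geq2$, are then equicontinuous on compact subsets of $[0,1]\times G$. As $k$ is arbitrary, $\Psi_t$ converges locally uniformly to a function $\Psi$ when $t\to\infty$ through all real values.

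The limit is nonnegative and nonzero, and it solves $\Delta\Psi+a\Psi=0$. It is therefore positive, by the strong maximum principle. Finally $a=\lambda_*$, because $-t^{-1}\log\mathsf k_t(e,e)$ tends to the bottom of the spectrum. The claim follows from $\mathsf k_t(x,y)=\mathsf k_t(e,x^{-1}y)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJ} J.-Ph. Anker and L. Ji, Heat kernel and Green function estimates on noncompact symmetric spaces, \emph{Geom. Funct. Anal.} 9 (1999).

\bibitem{AW} R. Azencott and E. N. Wilson, Homogeneous manifolds with negative curvature, I, \emph{Trans. Amer. Math. Soc.} 215 (1976); II, \emph{Mem. Amer. Math. Soc.} 178 (1976).

\bibitem{BBE} M. Babillot, Ph. Bougerol and L. \'Elie, The random difference equation $X_n=A_nX_{n-1}+B_n$ in the critical case, \emph{Ann. Probab.} 25 (1997).

\bibitem{BB1} T. B\'enard and E. Breuillard, The central limit theorem on nilpotent Lie groups, arXiv:2302.06024.

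\bibitem{BB2} T. B\'enard and E. Breuillard, Local limit theorems for random walks on nilpotent Lie groups, arXiv:2304.14551.

\bibitem{Bony} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, \emph{Ann. Inst. Fourier} 19 (1969).

\bibitem{Bo} Ph. Bougerol, Exemples de th\'eor\`emes locaux sur les groupes r\'esolubles, \emph{Ann. Inst. H. Poincar\'e Sect. B} 19 (1983).

\bibitem{Br} E. Breuillard, Random walks on Lie groups, survey notes, 2004.

\bibitem{Da} E. B. Davies, Non-Gaussian aspects of heat kernel behaviour, \emph{J. London Math. Soc.} 55 (1997).

\bibitem{DW1} D. Denisov and V. Wachtel, Random walks in cones, \emph{Ann. Probab.} 43 (2015), 992--1044.

\bibitem{DW2} D. Denisov and V. Wachtel, Alternative constructions of a harmonic function for a random walk in a cone, \emph{Electron. J. Probab.} 24 (2019), paper 92.

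\bibitem{DH} P. Diaconis and R. Hough, Random walk on unipotent matrix groups, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021).

\bibitem{Du} J. Duraj, Random walks in cones: the case of nonzero drift, \emph{Stochastic Process. Appl.} 124 (2014); arXiv:1306.5996.

\bibitem{Fe} W. Feller, \emph{An Introduction to Probability Theory and Its Applications}, Vol. II, 2nd ed., Wiley, 1971.

\bibitem{Gu} Y. Guivarc'h, Croissance polynomiale et p\'eriodes des fonctions harmoniques, \emph{Bull. Soc. Math. France} 101 (1973).

\bibitem{Hor} L. H\"ormander, Hypoelliptic second order differential equations, \emph{Acta Math.} 119 (1967).

\bibitem{Ho} R. Hough, The local limit theorem on nilpotent Lie groups, \emph{Probab. Theory Related Fields} 174 (2019).

\bibitem{Ko} G. Kozma, A graph counterexample to Davies' conjecture, \emph{Rev. Mat. Iberoam.} 30 (2014), 1--12.

\bibitem{LP1} \'E. Le Page and M. Peign\'e, A local limit theorem on the semi-direct product of $\R^{*+}$ and $\R^d$, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33 (1997).

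\bibitem{LP2} \'E. Le Page and M. Peign\'e, Local limit theorems on some non unimodular groups, \emph{Rev. Mat. Iberoam.} 15 (1999).

\bibitem{PPS} T. D. C. Pham, M. Peign\'e and D. T. Son, A local limit theorem for nonlattice multidimensional random walks in cones, arXiv:2603.26228.

\bibitem{St} C. Stone, A local limit theorem for nonlattice multi-dimensional distribution functions, \emph{Ann. Math. Statist.} 36 (1965).

\bibitem{Ta} P. Tang, Return probabilities on nonunimodular transitive graphs, \emph{Electron. J. Probab.} 27 (2022).

\bibitem{V1} N. Th. Varopoulos, Analysis on Lie groups, \emph{Rev. Mat. Iberoam.} 12 (1996).

\bibitem{V2} N. Th. Varopoulos, \emph{Potential Theory and Geometry on Lie Groups}, Cambridge University Press, 2020.

\end{thebibliography}

\end{document}
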